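\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{subl}[theo]{Sublemma}
\newtheorem{ques}[theo]{Question}
\newenvironment{rema}{\medskip\noindent{\bf Remark: }}{\medskip}
\newenvironment{demo}{\noindent{\bf Proof: }}{\hfill$\square$\medskip}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title{\bf The least M\"obius energy of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}

We show that the least M\"obius energy of the $(p,q)$-torus knot is $(4\pi^2+o(1))\,pq$ as $\min\{p,q\}\to\infty$. The lower bound follows from an inequality, valid for every knot, which bounds second differences of the Upsilon function of knot Floer homology by the energy, with the best possible constant. As a consequence the least energy is additive, to leading order, on connected sums of large positive torus knots.

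\tableofcontents

\vskip 5mm
\noindent{\bf keywords:} knot, M\"obius energy, torus knot, helicity, Upsilon invariant.

\section{Introduction.}

In 1991 O'Hara \cite{Oh} defined the energy of a knot $\gamma$ by
$$
E(\gamma)=\iint_{\gamma\times\gamma}\left(\frac1{|x-y|^2}-\frac1{d_\gamma(x,y)^2}\right)dx\,dy,
$$
where $d_\gamma$ is the distance along the knot. Let $E[K]$ be its infimum over a knot type $K$. In 1994 Freedman, He and Wang \cite{FHW} proved that $E$ is M\"obius invariant, that $E[K]$ is attained when $K$ is prime, and that $E[K]\ge 2\pi c(K)+4$, where $c(K)$ is the crossing number. Kim and Kusner \cite{KK} found critical torus knots among the orbits of circle actions, and the experiments of Kusner and Sullivan \cite{KS} indicate that minimization often breaks this symmetry. In 2004 Langevin and O'Hara \cite{LO} expressed $E$ through an infinitesimal cross-ratio, and showed for several related functionals that knotting forces a jump in their value. In 2012 Agol, Marques and Neves \cite{AMN} found the exact size of the jump for the cross energy of two-component links.

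For knots, the question of how much energy a given type costs has stayed open. As far as we know, $E[K]$ is not known for any non-trivial $K$, nor asymptotically for any of the classical families of prime knots. For the torus knot $T(p,q)$ with $p<q$, the crossing number $(p-1)q$ (\cite{Mu}) gives a lower bound of about $2\pi pq$. Our main result is the following.

\medskip
\noindent{\bf Theorem A.} {\it For coprime $p$ and $q$,
$$
E[T(p,q)]=(4\pi^2+o(1))\,pq\qquad\mbox{as }\min\{p,q\}\to\infty,
$$
uniformly in the ratio $p/q$.}

\medskip
The lower bound is a case of an inequality for all knots. Let $\Upsilon_K(t)$ be the concordance invariant of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}. For $\Lambda=2,4,8,\dots$ put
$$
D_\Lambda(K)=2\Lambda^2\left(\Upsilon_K(2/\Lambda)-2\Upsilon_K(1/\Lambda)\right).
$$

\medskip
\noindent{\bf Theorem B.} {\it For every $\eps>0$ there is a constant $C_\eps$ such that every knot $\gamma$, of type $K$, satisfies
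$$
\sum_{\Lambda=2,4,8,\dots}\Big(4\pi^2|D_\Lambda(K)|-(1+\eps)E(\gamma)\Big)_+\le C_\eps\,E(\gamma).
$$}

\noindent Thus $4\pi^2|D_\Lambda(K)|\le(1+2\eps)E(\gamma)$ for all $\Lambda$ with at most $C_\eps/\eps$ exceptions. By Theorem A the constant $4\pi^2$ cannot be increased.

\medskip
Where many strands run together, a knot resembles a divergence-free field, and the energy of such a field is at least $4\pi^2$ times its helicity. Two things keep this from being a proof. The helicity of a single curve is its writhe, which is not a knot invariant. Also, where only a few strands meet, linking is cheaper: the standard Hopf link pays only $2\pi^2$. We therefore need an invariant which reads the helicity where the strands are dense, and reads nothing where they are sparse. We show that $D_\Lambda$ is such an invariant, the threshold being about $\Lambda$ strands. It ignores sparse tangles, however long, because their torsion order in knot Floer homology is small.

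Several earlier ideas are used. Freedman and He \cite{FH} bounded helicity by conformally invariant energies. Gambaudo and Ghys \cite{GG} recovered helicity from the signatures of long orbits. Cutting torus links into blocks by saddle moves is due to Baader \cite{Ba}. Feller and Krcatovich \cite{FK} related the first singularity of $\Upsilon$ to the braid index. Pardon \cite{Pa} used integral geometry to cut knots by boxes. The sources of the analytic part are given in subsection \ref{ss:hel}.

\medskip
The plan is as follows.

Section 2 contains the estimates on the energy that we need, among them the helicity inequality.

In section 3 we study how $D_\Lambda$ behaves when a link is cut along spheres, and we compute it approximately for polygonal links.

In section 4 we prove Theorem B, by cutting an arbitrary knot along a random grid.

In section 5 we construct torus knots of nearly least energy, deduce Theorem A, and treat connected sums.

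Section 6 is an appendix, where the helicity inequality is proved.

\medskip
Knots are smooth or polygonal, and oriented. The letter $C$ denotes absolute constants, and $O(\cdot)$ has absolute constants too. Any dependence on a parameter is shown by a subscript. Finite configurations of points and segments are put in general position by small perturbations, without further comment.

\section{Energy and helicity.}

\subsection{Angles with chords.}

For $x,y\in\gamma$ let $\phi_x$ and $\phi_y$ be the angles between the chord $xy$ and the tangents at $x$ and $y$. Put
$$
J(\gamma)=\iint_{\gamma\times\gamma}\frac{\sin\phi_x\sin\phi_y}{|x-y|^2}\,dx\,dy .
$$
The next lemma is a variant of the bound for the average crossing number in \cite{FHW}.

\begin{lemm}\label{angles}
$J(\gamma)\le10E(\gamma)$.
\end{lemm}

\begin{demo}
Let $l$ be the length of $\gamma$. Fix $x$, and follow one of the two arcs of length $l/2$ that start at $x$. Let $r(s)$ be the distance to $x$, and $\phi(s)$ the angle at the moving point. Put $d=\max r$ and $v=\int_0^{l/2}(r^{-2}-s^{-2})\,ds$.

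The function $\sigma(s)=\int_0^s|\cos\phi|$ satisfies $r\le\sigma\le s$. Hence
$$
\int_\eps^{l/2}\frac{|\cos\phi|}{r^2}\,ds\ge\frac1\eps-\frac1d,
\qquad\mbox{and so}\qquad
\int_0^{l/2}\frac{1-|\cos\phi|}{r^2}\,ds\le v+\frac1d .
$$
If $d\le l/4$ then $v\ge\int_d^{l/2}(d^{-2}-s^{-2})\,ds\ge1/(2d)$. So in all cases $1/d\le2v+4/l$. Adding the two arcs and integrating in $x$, we get
$$
\iint\frac{1-|\cos\phi_y|}{|x-y|^2}\le3E+8\le5E .
$$
Finally, $\sin\phi_x\sin\phi_y\le(1-|\cos\phi_x|)+(1-|\cos\phi_y|)$.
\end{demo}

We use two integral-geometric consequences. First, the mean number of crossings of the projection of $\gamma$ in a random direction is the integral of the absolute value of the Gauss integrand, so it is at most $J/4\pi$. Secondly, for $f\ge0$,
\begin{equation}\label{planes}
\int_{S^2}d\nu\int_{\RR}dh\sum_{\substack{x\ne y\in\gamma\\ \nu\cdot x=\nu\cdot y=h}}f(x,y)
\le C\iint_{\gamma\times\gamma}f(x,y)\,\frac{\sin\phi_x\sin\phi_y}{|x-y|}\,dx\,dy .
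\end{equation}
This is the computation of Banchoff and Pohl \cite{BP}. By the area formula, the left side equals
$$
\iint\frac{f(x,y)}{|x-y|}\int_{\nu\perp x-y}|\nu\cdot t_x|\,|\nu\cdot t_y|,
$$
where $t_x,t_y$ are the unit tangents, and $|\nu\cdot t_x|\le\sin\phi_x$ when $\nu\perp x-y$.

\subsection{The helicity inequality.}\label{ss:hel}

The {\it helicity} of a divergence-free field $X=\curl A$ is $H(X)=\int A\cdot X$. Let $P$ be an oriented link, and let $X$ be the convolution of its tangent current with a smooth compactly supported probability density. By Gauss' formula, $H(X)$ is the mean of $\lk(P+u,P+u')$, where $u$ and $u'$ are chosen independently with that density.

\begin{prop}\label{helicity}
Every smooth, compactly supported, divergence-free field $X$ on $\RR^3$ satisfies
$$
4\pi^2|H(X)|\le\iint\frac{|X(x)|\,|X(y)|}{|x-y|^2}\,dx\,dy .
$$
\end{prop}

Gauss' formula gives this with $4\pi$ in place of $4\pi^2$, which is the bound used in \cite{FH}. The sharp bound for $H(X)$ in terms of $\|X\|_{3/2}^2$ is due to Wang and Zhang \cite{WZ}. It does not suffice here, because the Hardy--Littlewood--Sobolev inequality bounds the right side above by $\|X\|_{3/2}^2$, and not conversely. A complete proof of Proposition \ref{helicity} is given in the appendix. It adapts to self-dual forms an argument of Hijazi and Montiel \cite{HM} for spinors, and its boundary inequality is of the Reilly type studied by Raulot and Savo \cite{RS}.

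\section{The second difference of the Upsilon function.}

In this section $\Lambda$ is fixed, and we write $D$ for $D_\Lambda$.

\subsection{Review of two Floer invariants.}

Let $\FF=\ZZ/2$. The {\it torsion order} $\Ord(K)$ is the least $k\ge0$ such that $U^k$ annihilates the torsion submodule of the $\FF[U]$-module $HFK^-(K)$. We use the following published facts.

\medskip
(F1) (\cite{OSS}) The continuous function $\Upsilon_K$ on $[0,2]$ is a concordance invariant. It is additive under connected sum and changes sign under reflection. For $0\le t\le1$ it satisfies $|\Upsilon_K(t)|\le t\,g_4(K)$, where $g_4$ is the slice genus.

(F2) (\cite{OSS}) For $T(n,n+1)$, the function $\Upsilon$ agrees with $-n^2t(2-t)/4$ at the points $t=2i/n$, and is affine between consecutive such points.

(F3) (Juh\'asz, Miller and Zemke \cite{JMZ}) One has $\Ord(K\#K')=\max\{\Ord K,\Ord K'\}$, and $\Ord(K)$ is less than the bridge number of $K$. If there is a connected oriented cobordism of genus $g$ from $K$ to $K'$ without local maxima, then $\Ord K\le\Ord K'+2g$.

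\medskip
By a {\it saddle} we mean an oriented band move. If $s$ saddles change a knot $K$ into a knot $K'$, they form a connected cobordism of genus $s/2$ without local extrema. So
\begin{equation}\label{lipschitz}
|D(K)-D(K')|\le4\Lambda s,\qquad|\Ord K-\Ord K'|\le s .
\end{equation}

\begin{lemm}\label{blind}
If $\Ord(K)\le\Lambda-2$, then $D(K)=0$.
\end{lemm}

\begin{demo}
Let $\mathcal C$ be the knot Floer complex, which is bigraded, free and finitely generated over $\FF[U,V]$. For rational $t$, the complex $\mathcal C_t$ is obtained by substituting $U=v^{2-t}$ and $V=v^t$. A generator of Maslov grading $m$ and Alexander grading $a$ has degree $m-ta$ in $\mathcal C_t$. By definition, $\Upsilon_K(t)$ is the largest degree of a homogeneous non-torsion homology class.

The homology of $\mathcal C/U$, as an $\FF[V]$-module, is isomorphic to $HFK^-(K)$. So $\mathcal C$ has a bihomogeneous basis $x_0,x_i,y_i$ $(i\ge1)$ with
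$$
\partial x_0\equiv\partial y_i\equiv0,\qquad\partial x_i\equiv V^{k_i}y_i\pmod U,\qquad0\le k_i\le\Ord K .
$$
Let $0<t\le2/\Lambda$, so that $tk_i<2-t$. In $\mathcal C_t$ we have $\partial x_i=v^{tk_i}y_i'$, where $y_i'$ is homogeneous and is congruent to $y_i$ modulo a positive power of $v$. Thus $x_0,x_i,y_i'$ is again a homogeneous basis, and $\partial y_i'=0$. Write
$$
\partial x_0=v^{2-t}\Big(a_0x_0+\sum a_ix_i+\sum b_iy_i'\Big).
$$
The relation $\partial^2x_0=0$ gives first $a_0=0$, and then $a_i=0$. Hence $x_0-\sum b_iv^{2-t-tk_i}x_i$ is a cycle, and it generates the homology modulo torsion. So $\Upsilon_K(t)$ is the degree of $x_0$, which is affine in $t$. Since $\Upsilon_K(0)=0$, the function $\Upsilon_K$ is linear on $[0,2/\Lambda]$.
\end{demo}

\subsection{Cutting a link along spheres.}

\begin{defi}\rm
For each link $P$, with $|P|$ components, choose a knot $K_P$ obtained from $P$ by $|P|-1$ saddles. Put $D(P)=D(K_P)$ and $\Ord(P)=\Ord(K_P)$. Both are $0$ for the empty link.
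\end{defi}

Lemma \ref{blind} then holds for links. The next lemma shows in particular that the choice of $K_P$ matters little.

\begin{lemm}\label{cut}
If $s$ saddles change $P$ into the split union of links $P_i$, then
$$
\Big|D(P)-\sum D(P_i)\Big|\le8\Lambda(s+|P|-1),\qquad
\big|\Ord P-\max\Ord P_i\big|\le2(s+|P|-1).
$$
\end{lemm}

\begin{demo}
The split union has at most $s+|P|$ components. So at most $2(s+|P|-1)$ saddles change $K_P$ into the connected sum of the $K_{P_i}$. Apply (F1), (F3) and (\ref{lipschitz}).
\end{demo}

Smoothing a crossing is a saddle. Hence a link with a diagram of $c$ crossings satisfies
\begin{equation}\label{crude}
|D(P)|\le8\Lambda(c+|P|-1).
\end{equation}
Suppose next that a height function has $b$ local maxima on $P$. The components can be joined by thin bands along segments, each of which adds a bounded number of maxima. So (F3) and (\ref{lipschitz}) give
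\begin{equation}\label{bridge}
\Ord(P)\le Cb .
\end{equation}
In particular $\Ord(P)\le CN$ for a polygonal link with $N$ edges.

\medskip
Let a sphere meet $P$ transversally in $n$ points. Choose $n/2$ disjoint {\it closing arcs} on the sphere, each joining an entry point to an exit point. The $n/2$ saddles along these arcs split $P$ into an inner and an outer link. We call this {\it cutting} along the sphere. Cutting along several disjoint spheres gives one link, called a {\it piece}, in each complementary region. We use two kinds of cut.

(1) {\it Planar cuts.} The sphere bounds a tall cylinder over a convex polygon in a diagram. The closing arcs go up the wall, across the top and down again, and they project to disjoint chords. The outer piece has no crossings over the polygon.

(2) {\it Cubical cuts.} The sphere bounds a cube, and each closing arc has a bounded number of edges. Such arcs exist. Project radially to a round sphere, and take a matching by great-circle arcs of least total length. Two of its arcs cannot cross, since exchanging their ends would shorten it. When several cubes of a grid are used, we shrink them very slightly, the smaller ones by more, so that their boundaries are disjoint.

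\begin{lemm}\label{torus}
The torus links satisfy $|D(T(a,b))-ab|\le C\Lambda(a+b)$, and their mirror images satisfy the same bound with $-ab$ in place of $ab$.
\end{lemm}

\begin{demo}
By (F2), $\Upsilon_{T(n,n+1)}(t)+n^2t(2-t)/4$ lies between $0$ and $nt/2$. So $|D(T(n,n+1))-n^2|\le2\Lambda n$. Since $n-1$ saddles relate $T(n,n)$ to $T(n,n+1)$, we get $D(T(n,n))=n^2+O(\Lambda n)$.

The link $T(a,b)$ is the closure of the braid in which $a$ parallel strands cross over $b$ parallel strands. Let $a\le b$. A planar cut around an $a\times a$ block of crossings uses $2a$ saddles, and leaves $T(a,a)$, $T(a,b-a)$ and an unlink. So
$$
D(T(a,b))=a^2+D(T(a,b-a))+O(\Lambda a).
$$
Repeating this tiles an $a\times b$ rectangle by squares, whose sides add up to at most $a+b$. The mirror images are treated in the same way.
\end{demo}

\subsection{Polygonal links.}

\begin{lemm}\label{coarse}
A polygonal link $P$ with $N$ edges satisfies $|D(P)|\le C(N^2+\Lambda N)$.
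\end{lemm}

\begin{demo}
For $\Lambda$ below an absolute constant this follows from (\ref{crude}). If $N/\Lambda$ is small, then $D(P)=0$ by (\ref{bridge}) and Lemma \ref{blind}.

Otherwise we use the cutting lemma of Chazelle and Friedman \cite{CF}. It says that, given $N$ lines and $1<r<N$, the plane can be divided into $O(r^2)$ possibly unbounded triangles, the interior of each meeting at most $N/r$ of the lines. Apply it to the lines that carry the projected edges, with $r=C_0N/\Lambda$ for a large absolute constant $C_0$. After a small generic translation, each triangle meets $O(N/r)$ lines, and no crossing lies on a side.

Make planar cuts along the triangles, truncated to a large square and slightly shrunk. This uses $O(Nr)$ saddles. The outer piece is an unlink. Each inner piece has $O(N/r)$ edges, so its torsion order is at most $\Lambda-2$, and $D$ vanishes on it. Lemma \ref{cut} gives $|D(P)|\le C\Lambda(Nr+N)$.
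\end{demo}

The next lemma says that $D$ reads the linking of a dense polygonal link with a translate of itself.

\begin{lemm}\label{lattice}
Let $P$ be a polygonal link contained in a ball of radius $10L$. For each cube $c$ of a unit grid, let $a_c$ be the number of edges of $P$ that meet $c$. Then, for almost every $u$ with $|u|\le2$,
$$
|D(P)-\lk(P,P+u)|\le C\sum_ca_c^2+C_L\Lambda\sum_ca_c .
$$
\end{lemm}

\begin{demo}
Put $a=\sum a_c$, and fix a generic direction of projection. We build a link $P'$ that runs along the dual grid. Across each face, join the centres of the two adjacent cubes by as many close parallel strands as $P$ has points on that face, with the same number of each orientation. Place these strands side by side in the projection. Near each centre, join their ends by an oriented matching that has no crossings in the projection.

{\it Step 1.} Insert a braid of straight segments on one side of each face, and its inverse on the other side. In this way $P$ is isotoped so as to cross every face at the same points and in the same directions as $P'$. Inside a cube $c$, both links then consist of $O(a_c)$ segments. Cut both links along all the cubes, using the same closing arcs. The two pieces outside the cubes coincide. By Lemmas \ref{cut} and \ref{coarse},
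$$
|D(P)-D(P')|\le C\sum a_c^2+C\Lambda a .
$$

{\it Step 2.} Two adjacent strands of opposite orientations along a dual edge can be removed by one saddle and an isotopy, without changing the writhe $w$ of the diagram. After at most $Ca$ such saddles, the strands along each dual edge are coherently oriented. All crossings now lie in at most $C_L$ blocks, in each of which one coherent bundle crosses another. Planar cuts around these blocks use at most $C_La$ saddles. They leave an unlink, and one positive or negative torus link for each block. Lemmas \ref{cut} and \ref{torus} give
$$
|D(P')-w|\le C_L\Lambda a .
$$

{\it Step 3.} We have $w=\lk(P',P'+u')$ for a short vector $u'$ in the direction of projection. The cycles $P-P'$ and $(P+u)-(P'+u')$ bound 2-chains which consist, for each $c$, of $O(a_c)$ triangles within a bounded distance of $c$. A triangle meets a generic segment at most once. So $|\lk(P,P+u)-w|$ is at most $C\sum a_ca_{c'}$, summed over the pairs of cubes at bounded distance. This sum is at most $C\sum a_c^2$.
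\end{demo}

\section{The lower bound.}

In this section $\gamma$ is a smooth knot, $E=E(\gamma)$, and $L\ge2$ is an integer.

\subsection{A random grid.}

Choose a frame uniformly at random, and $\theta$ uniformly in $[0,1]$. Put $\ell_j=\ell_*L^{\theta-j}$ for $j\ge0$, where $\ell_*$ is much larger than the diameter of $\gamma$. Take a uniformly translated grid of side $\ell_0$ in this frame. Divide each cube of side $\ell_j$ into $L^3$ {\it children} of side $\ell_{j+1}$. We call the third axis {\it vertical}. Almost surely $\gamma$ is transverse to all faces, misses all edges, and has a regular vertical projection.

For a face $F$ of side $\ell$, let $n(F)$ be the number of points of $\gamma\cap F$, and put
$$
b(F)=\sum_{x\ne y\in\gamma\cap F}\log\frac{4\ell}{|x-y|}\ \ge\ n(F)(n(F)-1).
$$
By (\ref{planes}), the mean of $\sum b(F)$ over the faces of all sizes is at most
$$
\frac C{\log L}\iint\frac{\sin\phi_x\sin\phi_y}{|x-y|}\left(\int_{|x-y|/\sqrt2}^\infty\log\frac{4\ell}{|x-y|}\,\frac{d\ell}{\ell^2}\right)dx\,dy\le\frac{C\,J(\gamma)}{\log L}.
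$$
By Lemma \ref{angles} and Markov's inequality, we can fix a grid with the following properties. The knot lies in one cube of side $\ell_0$, called the {\it root}. Its vertical projection has at most $CE$ crossings. Moreover
\begin{equation}\label{faces}
\sum_Fb(F)\le\frac{CE}{\log L}.
\end{equation}
From now on a {\it cube} means the root or one of its descendants.

\begin{defi}\rm
Let $Q$ be a cube.

(1) Let $n(Q)$ be the number of points of $\gamma\cap\partial Q$, and let $M(Q)$ be the sum of $n(Q')$ over the children $Q'$ of $Q$. Note that $n(Q)\le M(Q)$.

(2) The {\it weight} $w(Q)$ is the sum of two terms. One is the number of crossings whose two preimages lie in different children of $Q$. The other is the sum of $b(F)$ over the faces of the children of $Q$.

(3) Fix closing arcs on the boundary of every cube. Let $P_Q$ be the piece that lies between $\partial Q$ and the boundaries of the children of $Q$.
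\end{defi}

Each weight is either $0$ or at least $1$. Since $n(F)\le1+\sqrt{b(F)}$, we have
\begin{equation}\label{weights}
\sum_Qw(Q)\le CE,\qquad M(Q)\le C_L\big(1+\sqrt{w(Q)}\big).
\end{equation}
The link $P_Q$ consists of closing arcs and of very short arcs of $\gamma$. So it is isotopic to a polygonal link with $O(M(Q))$ edges.

\subsection{From two lemmas to Theorem B.}

Given $\eta>0$ and $\Lambda$, call a cube {\it heavy} if $M(Q)>\eta\Lambda$, and {\it light} otherwise. By (\ref{weights}) there is $\Lambda_L\ge4$ such that, when $\eta\Lambda\ge\Lambda_L$, every heavy cube satisfies
\begin{equation}\label{heavyweight}
M(Q)^2\le C_L\,w(Q).
\end{equation}
In particular there are then only finitely many heavy cubes.

\begin{lemm}\label{light}
There is $\eta_L\in(0,1)$ such that, if $\eta\le\eta_L$ and $\eta\Lambda\ge\Lambda_L$, then
$$
\Big|D_\Lambda(\gamma)-\sum_{Q\ {\rm heavy}}D_\Lambda(P_Q)\Big|\le C\Lambda\sum_{Q\ {\rm heavy}}M(Q)+C_L\,\eta^3E .
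$$
\end{lemm}

Let $E_Q$ be the part of the integral $E(\gamma)$ taken over the pairs of points that lie in different children of $Q$. Let $B_Q$ be the sum of $b(F)$ over the faces of $Q$ and of its children.

\begin{lemm}\label{heavy}
For every cube $Q$ and every $\delta>0$,
$$
4\pi^2|D_\Lambda(P_Q)|\le(1+\delta)E_Q+C_\delta B_Q+C_{L,\delta}\,\Lambda M(Q).
$$
\end{lemm}

\noindent{\bf Proof of Theorem B, given the two lemmas: }
The integrand of $E$ is non-negative, so $\sum E_Q\le E$. By (\ref{faces}), $\sum B_Q\le CE/\log L$. Hence, when $\eta\le\eta_L$ and $\eta\Lambda\ge\Lambda_L$,
$$
4\pi^2|D_\Lambda(\gamma)|\le\Big(1+\delta+\frac{C_\delta}{\log L}+C_L\eta^3\Big)E+C_{L,\delta}\,\Lambda\sum_{M(Q)>\eta\Lambda}M(Q).
$$
Choose first $\delta$, then $L$, then $\eta$, so that the bracket is at most $1+\eps$. These choices depend only on $\eps$.

Now sum the last term over all powers of two with $\eta\Lambda\ge\Lambda_L$. For a given cube, the values of $\Lambda$ that occur add up to at most $2M(Q)/\eta$. By (\ref{heavyweight}) and (\ref{weights}), the total is at most $C_\eps E$.

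The remaining values of $\Lambda$ are less than $\Lambda_L/\eta$. For each of them, (\ref{crude}) gives $|D_\Lambda(\gamma)|\le C\Lambda E$.
\hfill$\square$

\subsection{The light cubes.}

A {\it region} $R$ is a cube $Q_0$ with finitely many non-overlapping smaller cubes, the {\it holes}, removed. Its {\it nodes} are the cubes contained in $Q_0$ and in no hole. Let $w(R)$ be the total weight of the nodes, and let $\beta(R)$ be one plus the number of holes. Let $P(R)$ be the piece that lies in $R$ when $\gamma$ is cut along $\partial Q_0$ and the boundaries of the holes.

\begin{subl}\label{tree}
If all nodes of $R$ are light and $\eta\Lambda\ge1$, then
$$
\Ord P(R)\le C_L\,\beta(R)\,h(w(R)),\qquad\mbox{where }h(w)=(\eta\Lambda)^{1/2}(1+w)^{1/4}.
$$
\end{subl}

The point is the exponent $1/4$. For a general link with $w$ crossings one could expect only $w^{1/2}$.

\medskip
\noindent{\bf Proof of Lemma \ref{light}, given the Sublemma: }
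Put $w_0=c_L\Lambda^2/\eta^2$. We choose $c_L>0$, and then $\eta_L$, so small that $w_0\ge1$ and the following holds. The torsion order is at most $\Lambda/2\le\Lambda-2$ for every $P_Q$ with $Q$ light, and for every $P(R)$ with light nodes, $\beta(R)\le2$ and $w(R)\le w_0$. This is possible by (\ref{bridge}) and the Sublemma. By Lemma \ref{blind}, $D_\Lambda$ vanishes on all these links.

We mark some cubes, in three steps.

(1) As long as possible, choose a minimal cube in which the cubes not yet used have total weight greater than $w_0$. Mark it, and declare it and all its descendants used. This marks at most $CE/w_0$ cubes.

(2) Mark all heavy cubes.

(3) For any two marked cubes, mark the smallest cube that contains both. This at most doubles the number of marked cubes.

Cut $\gamma$ along the boundaries of the marked cubes and of their children. The pieces are the links $P_Q$ with $Q$ marked, and links $P(R)$ for regions $R$ whose nodes are unmarked. Such a region has weight at most $w_0$ by (1), light nodes by (2), and at most one hole by (3). So only the pieces $P_Q$ with $Q$ heavy have $D_\Lambda\ne0$.

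Let $k$ be the number of heavy cubes. At most $k+CE/w_0$ marked cubes are light. So the number of saddles is at most
$$
\sum_{Q\ {\rm marked}}M(Q)\le\sum_{Q\ {\rm heavy}}M(Q)+\eta\Lambda\Big(k+\frac{CE}{w_0}\Big)
\le2\sum_{Q\ {\rm heavy}}M(Q)+\frac{C_L\eta^3E}{\Lambda}.
$$
Lemma \ref{cut} completes the proof.
\hfill$\square$

\medskip
\noindent{\bf Proof of Sublemma \ref{tree}: }
Write $w=w(R)$ and $\beta=\beta(R)$. By lightness and (\ref{weights}), every node satisfies
$$
M(Q)\le\min\{\eta\Lambda,\ C_L(1+\sqrt w)\}\le C_Lh(w).
$$
The cube $Q_0$ is a node, and each hole is a child of a node. So $\gamma$ meets $\partial R$ in at most $C_L\beta h(w)$ points. The number of components of $P(R)$ obeys a bound of the same form.

{\it The case $w=0$.} If both preimages of a crossing lie in $Q_0$, then they lie in the same hole. In each hole, smooth all these crossings according to the orientation, and discard the closed curves so produced. The new tangle in $Q_0$ has an embedded vertical projection. By a vertical isotopy we can arrange that the height has at most one interior local maximum on each of its components.

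Close this tangle by the closing arcs on $\partial Q_0$, and call the resulting link $P^*$. By (\ref{bridge}), $\Ord P^*\le C_L\beta h(0)$. When $P^*$ is cut along the holes, one of the pieces is $P(R)$. So Lemma \ref{cut} gives $\Ord P(R)\le C_L\beta h(0)$.

{\it The case $w>0$.} Let $Q$ be a minimal node such that the nodes contained in $Q$ have total weight greater than $w/2$. Cut $P(R)$ along $\partial Q$ and the boundaries of the children of $Q$, wherever it is not already cut. This uses at most $M(Q)$ saddles. The pieces are $P_Q$ and links $P(R')$, where $w(R')\le w/2$ and $\beta(R')\le\beta+1$. By Lemma \ref{cut} and (\ref{bridge}),
$$
\Ord P(R)\le\max_{R'}\Ord P(R')+C_L\beta h(w).
$$
After at most $1+\log_2w$ such steps the weight is less than $1$, hence zero. Therefore
$$
\Ord P(R)\le C_L\sum_{0\le j\le1+\log_2w}(\beta+j)\,h(2^{-j}w)\le C_L\,\beta\,h(w),
$$
since $h(2^{-j}w)\le C\,2^{-j/4}h(w)$ in this range of $j$.
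\hfill$\square$

\subsection{The heavy cubes.}

\noindent{\bf Proof of Lemma \ref{heavy}: }
Write $M=M(Q)$ and $D=D_\Lambda$. We may suppose that $M>0$. Rescale so that $Q$ is centred at the origin and its children are unit cubes.

{\it Step 1: a polygonal model.} In each child of $Q$, replace every arc of $\gamma$ by its chord. Let $\mu_0$ be the length measure of these chords.

We close up the chords outside $Q$ at random. For a face of $Q$ with outer normal $\nu$, let $B_\nu$ be the ball of radius $L$ about $4L\nu$. Let $B_*$ be the ball of radius $L$ about $(4L,4L,4L)$. Pair the exit points of $\gamma$ on $\partial Q$ with the entry points in any way. Join each pair $x,x'$, lying on faces with normals $\nu,\nu'$, by a path of four segments through three points of $B_\nu$, $B_*$ and $B_{\nu'}$. All these points are chosen uniformly and independently. The segments have length at least $1$ and do not enter $Q$. Let $\mu_1$ be their length measure, and let $P$ be the resulting link.

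Cut $P$ along $\partial Q$ and the boundaries of the children. We obtain $P_Q$, a link with $O(n(Q))$ edges, and a link with $O(n(c))$ edges for each child $c$. Since $n(F)^2\le b(F)+n(F)$, we have
\begin{equation}\label{squares}
n(Q)^2+\sum_cn(c)^2\le C(B_Q+M).
\end{equation}
So Lemmas \ref{cut} and \ref{coarse} give $|D(P)-D(P_Q)|\le C(B_Q+\Lambda M)$.

{\it Step 2: smoothing.} Fix a smooth probability density supported in the unit ball, and let $u,u'$ be independent with this density. Let $\kappa(z)$ be the mean of $|z+u-u'|^{-2}$. This kernel is positive definite, and it is comparable to $(1+|z|)^{-2}$. Moreover $\kappa(z)\le(|z|-2)^{-2}$ for $|z|>2$. Put
$$
\|\mu\|^2=\iint\kappa(x-y)\,d\mu(x)\,d\mu(y).
$$
We apply Lemma \ref{lattice} to $P$. A closing segment that meets a unit cube has length at least $1$ within distance $1$ of that cube. So, by (\ref{squares}),
$$
\sum a_c^2\le C(B_Q+M+\|\mu_1\|^2),\qquad\sum a_c\le C_LM .
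$$
Average the conclusion of Lemma \ref{lattice} over the translation $u'-u$, and apply Proposition \ref{helicity} to the smoothed link. We obtain
\begin{eqnarray}
4\pi^2|D(P_Q)|&\le&\|\mu_0+\mu_1\|^2+C\|\mu_1\|^2+CB_Q+C_L\Lambda M\nonumber\\
&\le&(1+\delta)\|\mu_0\|^2+C_\delta\|\mu_1\|^2+CB_Q+C_L\Lambda M.\label{step2}
\end{eqnarray}

{\it Step 3: the closing segments.} Let $f_x$ be the measure with density $|y-x|^{-2}$ on the ball $|y|\le10L$. The mean length measure of the path from $x$ to $x'$ is at most $C(f_x+f_{x'})$. For distinct points $x,x'$ on the same face of $Q$,
$$
\iint\kappa\,df_x\,df_{x'}\le C\int_{|y|\le10L}\frac{dy}{|y-x|^2\,|y-x'|}\le C\log\frac{4L}{|x-x'|}.
$$
For $x=x'$ the left side is at most $C_L$. Different paths are independent, and each path has norm at most $C_L$. Use the triangle inequality to separate the six faces. It follows that the mean of $\|\mu_1\|^2$ is at most $CB_Q+C_LM$. We fix a choice of paths for which $\|\mu_1\|^2$ satisfies this bound.

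{\it Step 4: the chords.} Let $\mu$ be the length measure of $\gamma$. For a child $c$ put $m_c=\mu_0(c)$. Then $m_c\le\mu(c)$ and $m_c\le n(c)$. Choose a measure $\mu'\le\mu$ on $Q$ with $\mu'(c)=m_c$ for every child.

There is $A=A(\delta)\ge1$ with the following property. If two children $c,c'$ are at distance at least $A$, then the supremum of $\kappa(x-y)$ over $c\times c'$ is at most $1+\delta$ times the infimum of $|x-y|^{-2}$ over $c\times c'$. Call such pairs of children {\it far}. The other pairs contribute at most $C_\delta\sum n(c)^2$ to $\|\mu_0\|^2$. The far pairs contribute at most $1+\delta$ times
$$
\iint_{\rm far}\frac{d\mu'\,d\mu'}{|x-y|^2}\le E_Q+\iint_{d_\gamma(x,y)\ge1}\frac{d\mu'(x)\,d\mu(y)}{d_\gamma(x,y)^2}\le E_Q+2M .
$$
By (\ref{squares}), $\|\mu_0\|^2\le(1+\delta)E_Q+C_\delta(B_Q+M)$. Insert this and Step 3 in (\ref{step2}), and rename $\delta$.
\hfill$\square$

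\section{Torus knots.}

\subsection{The lower bound in Theorem A.}\label{ss:lower}

Let $K$ be a connected sum of one or more positive torus knots $T(p_i,q_i)$, with all $p_i,q_i\ge n\ge4$. Put $\Sigma=\sum p_iq_i$. By (F1) and Lemma \ref{torus},
$$
D_\Lambda(K)\ge(1-C\Lambda/n)\,\Sigma .
$$
There are $k=\lfloor\frac12\log_2n\rfloor$ values of $\Lambda$ with $\Lambda\le\sqrt n$. Applying Theorem B to these values, we get
\begin{equation}\label{lower}
4\pi^2\Big(1-\frac C{\sqrt n}\Big)\Sigma\le\Big(1+\eps+\frac{C_\eps}k\Big)E[K].
\end{equation}
Hence $E[K]\ge(4\pi^2-o(1))\Sigma$ as $n\to\infty$.

\subsection{The upper bound in Theorem A.}

Let $2\le p<q$ be coprime, and put $\lambda=p/q$. We work in $S^3\subset\mathbb C^2$ with chordal distances, which is allowed by M\"obius invariance. For a smooth positive function $x(\tau)$ on $\RR/2\pi q\ZZ$, put
$$
\gamma(\tau)=\frac{\big(e^{i\lambda\tau},\ \lambda x(\tau)e^{i\tau}\big)}{\sqrt{1+\lambda^2x(\tau)^2}} .
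$$
The arguments of the two coordinates determine $\tau$. So $\gamma$ is embedded, and deforming $x$ to a constant shows that it is a $(p,q)$-torus knot. The critical knots of \cite{KK} have constant $x$. We shall instead let $x$ vary at random, so that the strands spread through space.

Put $\sigma=\tau-\tau'$. Let $\alpha,\beta\in[-\pi,\pi]$ be the reductions of $\lambda\sigma$ and $\sigma$ modulo $2\pi$. Write $x=x(\tau)$ and $x'=x(\tau')$, and use a dot for derivatives. A direct computation gives
$$
\frac{|\dot\gamma(\tau)|\,|\dot\gamma(\tau')|}{|\gamma(\tau)-\gamma(\tau')|^2}\le\sqrt{(1+\dot x(\tau)^2)(1+\dot x(\tau')^2)}\ k(x,x',\alpha,\beta),
$$
where
$$
k=\frac{\lambda^2\sqrt{(1+x^2)(1+x'^2)}}{2\left(\sqrt{(1+\lambda^2x^2)(1+\lambda^2x'^2)}-\cos\alpha-\lambda^2xx'\cos\beta\right)} .
$$
When $x$ and $x'$ stay in a compact interval $I\subset(0,\infty)$, we have, uniformly in $\lambda$,
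\begin{equation}\label{kernel}
k\le\frac{C_I}{(x-x')^2+\varrho^2},\qquad\mbox{where }\varrho^2=\frac{\alpha^2}{\lambda^2}+\beta^2 .
\end{equation}
Let $\varpi$ be the probability measure $2x(1+x^2)^{-2}dx$ on $(0,\infty)$. The following identity is proved in the appendix.

\begin{lemm}\label{potential}
For every $x>0$ one has $\iiint k(x,x',\alpha,\beta)\,d\varpi(x')\,d\alpha\,d\beta=4\pi^2\lambda$.
\end{lemm}

\begin{lemm}\label{riemann}
Put $g=\min\{\varrho^{-1},\varrho^{-2}\}$. If $|\sigma|\ge1$ in $\RR/2\pi q\ZZ$, then $\varrho\ge1/p$. Moreover, let $f(\alpha,\beta)$ be even in $\beta$ and decreasing in $|\beta|$, with $0\le f\le Ag$. Then
$$
\int_{|\sigma|\ge1}f\,d\sigma\le\frac p{2\pi\lambda}\iint f\,d\alpha\,d\beta+CA\log p .
$$
\end{lemm}

\begin{demo}
Each $\alpha$ comes from $p$ values of $\sigma$. Since $p$ and $q$ are coprime, the corresponding values of $\beta$ are $\alpha/\lambda+2\pi j/p$ modulo $2\pi$, and $j=0$ corresponds to $\sigma=\alpha/\lambda$. If $\varrho<1/p$, then $j=0$, and so $|\sigma|<1$.

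We have $d\sigma=d\alpha/\lambda$. For fixed $\alpha$, the values with $|\beta|\ge2\pi/p$ contribute at most $\frac p{2\pi}\int f\,d\beta$, by monotonicity. At most two values remain. For them $\varrho\ge\max\{|\alpha|/\lambda,1/p\}$, so after integration in $\alpha$ they contribute at most $CA\log p$.
\end{demo}

\begin{prop}\label{upper}
$E[T(p,q)]\le(4\pi^2+o(1))\,pq$ as $p\to\infty$, uniformly in $q>p$.
\end{prop}

\begin{demo}
Fix a small $\eps>0$ and a large $B$. Choose a compact interval $I_0\subset(0,\infty)$ with $\varpi(I_0)\ge1-\eps$. Divide $\RR/2\pi q\ZZ$ into arcs of length between $B$ and $2B$. Give each arc an independent random value, whose law is $\varpi$ conditioned on $I_0$. Interpolate these values smoothly within distance $1$ of the division points. This defines a function $Y(\tau)$. Call the set where we interpolate the {\it transition set}. Its length is $O(q/B)$.

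Let $\{\chi_j\}$ be a smooth partition of unity with supports of length less than $1$, with overlap at most $2$, and with uniformly bounded derivatives. Let the $e_j$ be uniform on $[0,1]$, independent of each other and of $Y$. Put
$$
x(\tau)=Y(\tau)+h\sum_je_j\chi_j(\tau).
$$
Choose $h=h(\eps)>0$ so small that, outside the transition set, $|\dot x|\le\eps$ and the law of $x(\tau)$ is at most $(1+3\eps)\varpi$. All values of $x$ lie in a compact interval $I$ that depends only on $\eps$. The first three derivatives of $x$ are bounded by $C_\eps$.

If $|\sigma|\ge1$, then some $\chi_j$ is at least $1/2$ at $\tau$ and vanishes at $\tau'$. So $x(\tau)-x(\tau')$ has density at most $2/h$. By (\ref{kernel}), the mean of the integrand of $E$ is then at most $C_\eps g$. Note also that $\iint g\,d\alpha\,d\beta\le C\lambda$. We divide the pairs $(\tau,\tau')$ into four classes.

(1) $|\sigma|\le1$. The curve $\gamma/\lambda$ has speed bounded above and below, and bounded curvature. Its chords have length at least $|\sigma|/C_\eps$ in this range. So the regularized integrand is bounded, and these pairs contribute at most $C_\eps q$.

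(2) $1\le|\sigma|\le2B$. Here $\varrho\ge\max\{1/p,{\rm dist}(\sigma,2\pi\ZZ)\}$. The mean contribution is at most $C_\eps Bq\log p$.

(3) $|\sigma|>2B$, and one of the two points is in the transition set. By Lemma \ref{riemann} with $f=g$, the mean contribution is at most $C_\eps pq/B$.

(4) All other pairs. Here $x(\tau)$ and $x(\tau')$ are independent. The mean of the integrand is at most $(1+C\eps)f$, where $f=\iint_{I\times I}k\,d\varpi\,d\varpi\le C_\eps g$. By Lemmas \ref{potential} and \ref{riemann}, the mean contribution is at most
$$
(1+C\eps)\,2\pi q\,\Big(\frac p{2\pi\lambda}\,4\pi^2\lambda+C_\eps\log p\Big).
$$

Some choice of $x$ therefore gives
$$
\frac{E(\gamma)}{pq}\le(1+C\eps)\,4\pi^2+\frac{C_\eps}B+\frac{C_\eps B\log p}p .
$$
Let $p\to\infty$, then $B\to\infty$, and then $\eps\to0$.
\end{demo}

Together with subsection \ref{ss:lower}, this proves Theorem A.

\subsection{Connected sums, and questions.}

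Tying one summand on a very small scale shows that $E[K\#K']\le E[K]+E[K']-4$. Kusner and Sullivan \cite{KS} conjectured that equality always holds. Combining this inequality with (\ref{lower}) and Theorem A, we get their conjecture to leading order for the following family.

\begin{coro}
For every $\eps>0$ there is $n$ with the following property. Let $K_1,\dots,K_m$ be positive torus knots all of whose parameters are at least $n$. Then, whatever $m$ is,
$$
(1-\eps)\sum_iE[K_i]\le E[K_1\#\cdots\#K_m]\le\sum_iE[K_i].
$$
\end{coro}

We have determined the least energy only to leading order, and we have not determined the shape of the minimizers.

\begin{ques}
Suppose that $p\to\infty$ and $p/q\to\lambda\in(0,1]$. After M\"obius transformations, do the minimizers of type $T(p,q)$ distribute themselves along the flow $(e^{i\lambda\tau}z_1,e^{i\tau}z_2)$ according to the law $\varpi$, as our examples do?
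\end{ques}

\begin{ques}
For $p<q$, is $4\pi^2pq-E[T(p,q)]$ of order $q\sqrt p$?
\end{ques}

\section{Appendix.}

\subsection{Potentials in the four-ball.}\label{ss:pot}

For a smooth positive function $\rho$ on $S^3$, put
$$
U(z)=\frac1{2\pi^2}\int_{S^3}\frac{\rho(y)}{|z-y|^2}\,dy,\qquad|z|\le1,
$$
and let $V$ be the restriction of $U$ to $S^3$. With $r=|z|$ we have
$$
(r\partial_r+1)|z-y|^{-2}=(1-r^2)|z-y|^{-4}.
$$
So $r\partial_rU+U$ is the Poisson integral of $\rho$. Hence $U$ is the unique harmonic function, smooth on the closed ball, with
\begin{equation}\label{robin}
\partial_rU+U=\rho\qquad\mbox{on }S^3 .
\end{equation}

\noindent{\bf Proof of Lemma \ref{potential}: }
Put $Z=(i\lambda z_1,iz_2)$ and $R^2=(1+\lambda)/(1-\lambda)$. The function
$$
U(z)=\frac2{1-\lambda}\Big((|z|^2+R^2)^2-4R^2|z_1|^2\Big)^{-1/2}
$$
is a multiple of $\int|z-y|^{-2}dy$, taken over the circle $\{|y_1|=R,\ y_2=0\}$. So it is harmonic near the closed ball. On $S^3$ one computes $U=|Z|^{-1}$ and $\partial_rU+U=\lambda|Z|^{-3}$. By (\ref{robin}),
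$$
\int_{S^3}\frac{\lambda\,|Z(z)|\,|Z(y)|^{-3}}{|z-y|^2}\,dy=2\pi^2\qquad\mbox{for }z\in S^3 .
$$
Take $z$ with coordinate $x$ and both arguments zero, and $y$ with coordinate $x'$ and arguments $\alpha,\beta$. Then $k=|Z(z)|\,|Z(y)|\,|z-y|^{-2}$, and
$$
|Z(y)|^{-4}dy=(2\lambda^2)^{-1}\,d\varpi(x')\,d\alpha\,d\beta .
$$
The identity follows.
\hfill$\square$

\subsection{Proof of the helicity inequality.}

The operator $\curl$ is self-adjoint on the divergence-free fields of $S^3$, and it has no kernel there. So every smooth divergence-free field is a sum $Y=Y_++Y_-$ of smooth fields in its positive and negative spectral subspaces.

\begin{lemm}\label{reilly}
With $\rho$ and $V$ as in subsection \ref{ss:pot},
$$
\pm\int_{S^3}V^{-2}\,Y_\pm\cdot\curl Y_\pm\ \ge\ 2\int_{S^3}\rho\,V^{-3}|Y_\pm|^2 .
$$
\end{lemm}

\noindent{\bf Proof of Proposition \ref{helicity}, given the Lemma: }
Both sides are conformally invariant when $X$ is regarded as a flux. So we may take $X$ to be a smooth divergence-free field on $S^3$. After a reflection we may suppose that $H(X)\ge0$. Let $\rho\ge|X|$ be smooth and positive.

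Choose $A$ with $\curl A=X$. By adding a gradient to $A$, we arrange that $Y=VA$ is divergence-free. Put $A_\pm=Y_\pm/V$, so that $A=A_++A_-$ and
$$
A_\pm\cdot\curl A_\pm=V^{-2}Y_\pm\cdot\curl Y_\pm .
$$
By the symmetry of $\curl$ and Lemma \ref{reilly},
$$
\int X\cdot(A_+-A_-)=\int A_+\cdot\curl A_+-\int A_-\cdot\curl A_-\ge2\int\frac\rho V|A_+|^2 .
$$
Therefore
\begin{eqnarray*}
H(X)&=&2\int X\cdot A_+-\int X\cdot(A_+-A_-)\ \le\ 2\int\rho\Big(|A_+|-\frac{|A_+|^2}V\Big)\\
&\le&\frac12\int\rho V\ =\ \frac1{4\pi^2}\iint\frac{\rho(x)\rho(y)}{|x-y|^2}\,dx\,dy .
\end{eqnarray*}
Let $\rho$ decrease to $|X|$.
\hfill$\square$

\medskip
\noindent{\bf Proof of Lemma \ref{reilly}: }
A reflection exchanges the two signs, so let $Y=Y_+$. Identify $\RR^4$ with the quaternions, and let $J_1,J_2,J_3$ be the left multiplications by $i,j,k$. The fields $\xi_a(z)=J_az$ form an orthonormal frame of $S^3$, and $\nabla_v\xi_a=\xi_a\times v$. For $Y=\sum f_a\xi_a$ this gives
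$$
\dive Y=\sum\xi_a\cdot\nabla f_a,\qquad\curl Y=2Y+\sum\nabla f_a\times\xi_a .
$$
Let $F=(f_1,f_2,f_3)$ also denote the harmonic extension of the components to the ball. We claim that
\begin{equation}\label{selfdual}
\sum J_a\nabla f_a=0\ \mbox{ in the ball},\qquad\sum(\partial_rf_a)\,\xi_a=\curl Y-2Y\ \mbox{ on }S^3 .
\end{equation}
The eigenfunction expansion of $Y$ converges smoothly. So it is enough to treat the case $\curl Y=mY$ with $m>0$. Extend the $f_a$ homogeneously, with degree $m-2$. On $S^3$, the normal part of $\sum J_a\nabla f_a$ is $-\dive Y=0$. Its tangential part is $(m-2)Y-(\curl Y-2Y)=0$.

Thus the self-dual form $\sum f_a\langle J_a\cdot,\cdot\rangle$ is co-closed, hence closed, and so the $f_a$ are harmonic. Being homogeneous of degree greater than $-2$, they are polynomials. They are therefore the harmonic extensions, and (\ref{selfdual}) follows.

At a point where $F\ne0$, rotate the $J_a$ among themselves so that $F=(|F|,0,0)$. Then $\nabla|F|=\nabla f_1$ at that point, and (\ref{selfdual}) gives $|\nabla f_1|^2\le2(|\nabla f_2|^2+|\nabla f_3|^2)$. So we have the refined Kato inequality
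$$
2|\nabla F|^2\ge3\big|\nabla|F|\big|^2 .
$$
Put $u=\log U$. Since $U$ and $F$ are harmonic,
$$
U^2\dive\Big(U^2\,\nabla\frac{|F|^2}{U^4}\Big)=2|\nabla F|^2-6\,\nabla|F|^2\cdot\nabla u+12|F|^2|\nabla u|^2 .
$$
Where $F\ne0$, the right side is at least $3\big|\nabla|F|-2|F|\nabla u\big|^2$. Where $F=0$, it equals $2|\nabla F|^2$. So the divergence is non-negative everywhere. Integrate it over the ball, and use (\ref{robin}) and (\ref{selfdual}):
$$
0\le\int_{S^3}V^{-2}\Big(2\,Y\cdot(\curl Y-2Y)-4\,\frac{\rho-V}V\,|Y|^2\Big)
=2\int_{S^3}\Big(\frac{Y\cdot\curl Y}{V^2}-\frac{2\rho|Y|^2}{V^3}\Big).
$$
\hfill$\square$

\end{document}
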